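\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\normalfont(\roman*),leftmargin=2pc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\bfA}{\mathbf A}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\RP}{\mathbb R\mathbf P^2}
\newcommand{\OO}{\mathscr O}
\newcommand{\FF}{\mathscr F}
\newcommand{\LL}{\mathscr L}
\newcommand{\sA}{\mathscr A}
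\newcommand{\XX}{\mathcal X}
\newcommand{\WW}{\mathcal W}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\Gr}{\mathrm{Gr}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Homotopy groups and Gr\"obner degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ramkumar proved that square-free Gr\"obner degenerations preserve the weight-zero part of rational cohomology. We show that they also preserve the topological fundamental group, and that integral weight-zero cohomology is preserved in degrees at most two but not in degree three. For a smooth or klt variety, the simplicial complex of the initial ideal is $2$-connected, and it is contractible in dimension at most three. We construct a klt Fano fourfold for which it is not contractible.
\end{abstract}

\maketitle

\section{Introduction}

Let $I$ be a homogeneous ideal in the standard graded ring $S=\CC[x_1,\dots,x_n]$, with $X=\Proj(S/I)$ nonempty. Suppose that, for some term order, the initial ideal of $I$ is the Stanley--Reisner ideal $I_\Delta$ of a simplicial complex $\Delta$. Choose $\omega\in\ZZ^n$ with $\mathrm{in}_\omega(I)=I_\Delta$, and let $\XX$ be the closure of the image of
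$$
X\times\Gm\longrightarrow\PP^{n-1}\times\bfA^1,\qquad (p,t)\longmapsto([t^{\omega_1}p_1:\dots:t^{\omega_n}p_n],t).
$$
The flat family $\XX\to\bfA^1$ is a square-free Gr\"obner degeneration, with fibers $\XX_1=X$ and $\XX_0=Y:=\Proj(S/I_\Delta)$.

\begin{definition}
In this situation we call $\Delta$ an \textbf{initial complex} of $X$, and of any scheme isomorphic to $X$.
\end{definition}

We study how much of the topology of $\Delta$ is determined by $X$. Kalkbrener and Sturmfels showed that $\Delta$ is strongly connected when $X$ is irreducible \cite{KS}. The theorem of Conca and Varbaro \cite{CV} identifies the Betti numbers of $\Delta$ with the numbers $h^i(X,\OO_X)$. Constantinescu, De Negri and Varbaro conjectured that $\Delta$ is acyclic over the ground field when $X$ is smooth and connected, and showed that it is contractible for degree reverse lexicographic orders \cite{CDNV}. For smooth curves $\Delta$ is a tree \cite{HTVW}. Ramkumar recently settled the conjecture in characteristic zero by means of the following theorem.

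\begin{thm}[{\cite[Theorems 1.5 and 1.6, Corollary 3.11]{Ram}}]\label{thm:Ram}
For all $i$ we have
$$
W_0H^i(X,\QQ)\cong H^i(\Delta,\QQ)\quad\text{and}\quad \Gr^0_FH^i(X,\CC)\cong H^i(X,\OO_X)\cong H^i(\Delta,\CC).
$$
If $X$ has rational singularities, these groups vanish for $i>0$.
\end{thm}

We extend both isomorphisms from rational cohomology to homotopy. The inclusion $Y\subseteq\XX$ is a homotopy equivalence in the Euclidean topology, and $Y$ has a moment map to $|\Delta|$. Composing gives a specialization map $\mathrm{sp}\colon X\to|\Delta|$. Our first result needs no hypothesis on the singularities of $X$.

\begin{thm}\label{thm:pi1}
The map $\mathrm{sp}$ is bijective on connected components, and on each component it induces an isomorphism
$$
\pi_1(X(\CC))\xrightarrow{\ \sim\ }\pi_1(\Delta).
$$
Thus every complex local system $\LL$ of finite rank on $X$ comes from $\Delta$. For each such $\LL$ and all $i$, pullback is an isomorphism $H^i(\Delta,\LL)\to H^i(X,\LL\otimes_\CC\OO_X)$. If $X$ is normal and connected, then $X(\CC)$ is simply connected.
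\end{thm}

The case $\LL=\CC$ is the second isomorphism of Theorem \ref{thm:Ram}. To extend the first, we use the Berkovich space $X^\Ber$ of $X$ over the trivially valued field $\CC$. Its rational cohomology is $W_0H^\bullet(X,\QQ)$, so $H^\bullet(X^\Ber,\ZZ)$ is an integral form of weight-zero cohomology.

\begin{thm}\label{thm:weight}
There is a natural map $\rho\colon X^\Ber\to|\Delta|$ that is bijective on $\pi_0$ and $\pi_1$, surjective on $\pi_2$, and an isomorphism on rational cohomology. In particular,
$$
\rho^*\colon H^i(\Delta,\ZZ)\longrightarrow H^i(X^\Ber,\ZZ)
$$
is bijective for $i\le2$ and injective for $i=3$.
\end{thm}

The same method strengthens the acyclicity conjectured in \cite{CDNV}.

\begin{thm}\label{thm:klt}
Suppose that $X$ is connected and is smooth or, more generally, klt. Then $\pi_1(\Delta)=\pi_2(\Delta)=0$ and all homotopy groups of $\Delta$ are finite. If $\dim X\le3$, then $\Delta$ is contractible.
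\end{thm}

One might expect $\rho$ to be a homotopy equivalence. This is false, and none of the numerical bounds in Theorems \ref{thm:weight} and \ref{thm:klt} can be improved. We write $\Sigma$ for suspension.

\begin{thm}\label{thm:sharp}
\leavevmode
\begin{enumerate}
\item There is a normal projective threefold with one initial complex that is contractible and another that is homotopy equivalent to $\Sigma\RP$. For the first, $\rho$ is not injective on $\pi_2$ and $\rho^*$ is not surjective on $H^3(-,\ZZ)$.
\item The weighted projective space $\PP(2,2,2,2,3,3,3)$ has an initial complex homotopy equivalent to $\Sigma^2\RP$. Here $\rho$ is not surjective on $\pi_3$ and $\rho^*$ is not injective on $H^4(-,\ZZ)$.
\item There is a klt Fano fourfold with an initial complex homotopy equivalent to $\Sigma^2\RP$.
\end{enumerate}
\end{thm}

The argument of \cite{Ram} rests on the fact that $Y$ is Du Bois. That property does not control fundamental groups: an Enriques surface degenerates isotrivially to the cone over a sufficiently ample smooth curve, and this cone is Du Bois and simply connected. We use the Hilbert polynomial of $Y$ instead. A local system that is nontrivial on the part of $X$ collapsing to a point of $Y$ forces every limit of twisted sections to vanish at that point. This leaves fewer sections than Riemann--Roch requires. For $\pi_1$ we count $L^2$ sections on the universal cover, following the use of Atiyah's index theorem by Gromov \cite{Gro} and Takayama \cite{Tak}. For $\pi_2$ we count sections of vector bundles twisted by a gerbe. The assertions about rational cohomology in Theorems \ref{thm:weight} and \ref{thm:klt} rely on Theorem \ref{thm:Ram}.

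\section*{Future Directions}

All the varieties in Theorem \ref{thm:sharp} are singular, and we have not been able to decide the following.

\begin{question}
Is every initial complex of a smooth connected variety of dimension at least four contractible?
\end{question}

By Theorem \ref{thm:klt}, the only obstruction in dimension four is the finite group $H_3(\Delta,\ZZ)$.

\section{Berkovich spaces and \texorpdfstring{$L^2$}{L2} sections}

This section collects the analytic background. Schemes are of finite type over $\CC$. Unless we say otherwise, topological notions refer to the complex points with the Euclidean topology.

For a projective scheme $Z$, a point of $Z^\Ber$ is a scheme-theoretic point of $Z$ together with an absolute value on its residue field that is trivial on $\CC$. The space $Z^\Ber$ is compact and Hausdorff.

\begin{thm}\label{thm:Ber}
Let $Z$ be a projective scheme.
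\begin{enumerate}
\item $Z^\Ber$ has the homotopy type of a finite simplicial complex \cite[Chapter 14]{HL}.
\item $H^i(Z^\Ber,\QQ)\cong W_0H^i(Z,\QQ)$ for all $i$ \cite[Theorem 1.1]{Ber00}.
\item $Z^\Ber$ is contractible if $Z$ is smooth and connected, or is a toric variety \cite{Ber99,Thu}.
\end{enumerate}
\end{thm}

Let $\mathcal Z\to\bfA^1$ be flat and projective, with $\mathcal Z|_{\Gm}=Z\times\Gm$. Put $\mathfrak Z=\varprojlim\mathcal Z'_0$, where $\mathcal Z'$ runs over the blow-ups of $\mathcal Z$ with center in $\mathcal Z_0$ and the special fibers carry the Zariski topology. This is the adic space of $Z$ over $\CC((t))$, and its maximal Hausdorff quotient is the Berkovich space of $Z$ over $\CC((t))$ \cite[Theorems 2.22 and 2.24]{Sch}. We normalize $|t|=e^{-1}$. Restricting absolute values then gives a continuous map
$$
r\colon\mathfrak Z\longrightarrow Z^\Ber.
$$

\begin{remark}\label{rem:RZ}
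We will use two properties of this construction.
\begin{enumerate}
\item Since $\mathfrak Z$ is a limit of spectral spaces, its cohomology with coefficients in a sheaf from $\mathcal Z_0$ is the colimit of the Zariski cohomology of the $\mathcal Z'_0$. The same holds for the category of torsors under a discrete group.
\item Pullback of such torsors along $r$ is fully faithful. Indeed, $r$ is a composite of two closed surjections with connected fibers. The fibers of the first are closures of points, and those of the second are annuli $\{|t|=e^{-1}\}$.
\end{enumerate}
\end{remark}

Now let $G$ be a countable group. A Hilbert $G$-module $M$ has a von Neumann dimension $\dim_GM$, and a bounded equivariant map $\phi\colon M\to M'$ satisfies
\begin{equation}\label{eq:dim}
\dim_GM\le\dim_G\ker\phi+\dim_GM'.
\end{equation}
The functions in $L^2(G)$ that are invariant under right translation by a subgroup $G'$ form a module of dimension $1/|G'|$, read as $0$ if $G'$ is infinite. See \cite[Chapter 1]{Luc}.

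Let $Z$ be connected, reduced and projective, with universal cover $\widetilde Z$ and fundamental group $G$. Campana--Demailly \cite{CD} and Eyssidieux \cite{Eys} attach groups $H^q_{(2)}(\widetilde Z,\FF)$ to every coherent sheaf $\FF$ on $Z$. These groups have long exact sequences and Leray spectral sequences. They have finite $G$-dimension, and
\begin{equation}\label{eq:index}
\sum_q(-1)^q\dim_GH^q_{(2)}(\widetilde Z,\FF)=\chi(Z,\FF);
\end{equation}
see \cite[3.2, 3.3 and 5.1]{CD}. If $\FF$ is a hermitian line bundle, then $H^0_{(2)}(\widetilde Z,\FF)$ is a Hilbert $G$-module of holomorphic sections on $\widetilde Z$. By the Cauchy inequalities, the sum of $|s|^2$ over a fiber of $\widetilde Z\to Z$ is at most a fixed constant times the squared Hilbert norm of $s$.

\begin{lemma}\label{lem:L2}
For $m\gg0$ we have $\dim_GH^0_{(2)}(\widetilde Z,\OO_Z(m))=\chi(Z,\OO_Z(m))$.
\end{lemma}

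\begin{proof}
By \eqref{eq:index}, it suffices to show that $H^q_{(2)}(\widetilde Z,\FF(m))=0$ for every coherent $\FF$, all $q>0$ and $m\gg0$. We induct on the dimension of the support. After filtering $\FF$ and twisting, we may assume that $\FF=\OO_{Z'}$ with $Z'$ integral. Take a projective resolution $p\colon Z''\to Z'$ and an ample line bundle $A$ on $Z''$, and put $\mathscr G=p_*(\omega_{Z''}\otimes A)$. The higher direct images vanish. Hence the $L^2$ Kodaira vanishing theorem on the induced cover of $Z''$ \cite[\S4]{CD} gives the claim for $\mathscr G$. Some twist of $\mathscr G$ embeds in $\OO_{Z'}$ with a cokernel of smaller support, which completes the induction.
\end{proof}

\section{Stanley--Reisner schemes}

We record the three properties of $Y=\Proj(S/I_\Delta)$ that we need.

\begin{notation}
Faces of $\Delta$ are nonempty. For a face $\tau$, let $Y_\tau\cong\PP^{|\tau|-1}$ be the corresponding coordinate subspace, and put $x^\tau=\prod_{j\in\tau}x_j$. The reduced divisor $V(x^\tau)\subseteq Y_\tau$ is the union of the $Y_{\tau'}$ with $\tau'\subsetneq\tau$, and we write $Y_\tau^\circ$ for its complement. The \textbf{moment map} $\nu\colon Y\to|\Delta|$ sends $y$ to the point with barycentric coordinates $|y_j|/\sum_k|y_k|$.
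\end{notation}

Adding the faces in order of increasing dimension gives a filtration of $\OO_Y$ with quotients $\OO_{Y_\tau}(-|\tau|)$. So every vector bundle $\FF$ on $Y$ satisfies
\begin{equation}\label{eq:chi}
\chi(Y,\FF(m))=\sum_{\tau}\chi(Y_\tau,\FF(m-|\tau|)).
\end{equation}
In particular, the Hilbert polynomial of $X$ and $Y$ is $P(m)=\sum_\tau\binom{m-1}{|\tau|-1}$.

\begin{lemma}\label{lem:interp}
Let $m\ge n$ and $y_0\in Y$. There is a set $T\subseteq Y$ of $P(m)$ points, containing $y_0$, with the following property. Suppose that $Z\subseteq Y$ contains $T$ and that, for every facet $\sigma$, the set $Z\cap Y_\sigma$ is the common zero set of a family of forms of degree $m$. Then $Z=Y$.
\end{lemma}

\begin{proof}
The forms of degree $m-|\tau|$ on $Y_\tau$ make up a space of dimension $\binom{m-1}{|\tau|-1}$. Choose that many points of $Y^\circ_\tau$ imposing independent conditions on this space, starting with $y_0$ if $y_0\in Y^\circ_\tau$. Let $T$ be the union of these sets. We show by induction on $|\tau|$ that $Y_\tau\subseteq Z$. By induction, each form defining $Z\cap Y_\tau$ is divisible by $x^\tau$. The quotient vanishes at the chosen points, so it is zero.
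\end{proof}

\begin{lemma}\label{lem:moment}
The map $\nu$ has a continuous section and is bijective on $\pi_0$ and $\pi_1$. For a complex local system $\LL$ of finite rank on $\Delta$, pullback is an isomorphism $H^i(\Delta,\LL)\to H^i(Y,\nu^*\LL\otimes\OO_Y)$.
\end{lemma}

\begin{proof}
The points with nonnegative real coordinates give a section. Cover $|\Delta|$ by its facets and $Y$ by their preimages. The nonempty intersections are simplices and projective spaces, respectively. They are simply connected, so van Kampen's theorem gives the claim on $\pi_0$ and $\pi_1$. For the last claim, compare the Mayer--Vietoris spectral sequences of the two covers, using the resolution of $\OO_Y$ in \cite[Lemma 3.8]{Ram}. Their first pages agree because $H^\bullet(Y_\tau,\OO_{Y_\tau})=\CC$.
\end{proof}

\section{Degenerations and homotopy groups}

We now study the fibers of modifications of $\XX$ and deduce Theorems \ref{thm:pi1}, \ref{thm:weight} and \ref{thm:klt}. For a morphism $\pi\colon\WW\to\XX$ and a closed point $y\in\XX$, we write $E_y$ for the reduced fiber over $y$.

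\begin{definition}
A \textbf{model} is a projective morphism $\pi\colon\WW\to\XX$ that is an isomorphism over $\Gm$, such that $t$ is a nonzerodivisor on $\OO_\WW$ and $\OO_\WW$ is integrally closed in $\OO_\WW[1/t]$.
\end{definition}

\begin{remark}\label{rem:models}
A flat family with reduced special fiber satisfies the last condition: if $a/t^k$ is integral and $k\ge1$, then $a$ is nilpotent modulo $t$. So $\XX$ is a model, and every model has $\pi_*\OO_\WW=\OO_\XX$ and connected fibers. Since $\XX$ is regular at the generic points of $Y$, the map $\pi$ is an isomorphism over these points.

Taking integral closures shows that every blow-up of $\XX$ with center in $Y$ is dominated by a model. After a base change $t\mapsto t^N$, we may also arrange that $\WW_0$ is reduced, by the reduced fiber theorem \cite{BLR}. This base change only replaces $\omega$ by $N\omega$, and it does not change the homotopy class of $\mathrm{sp}$.
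\end{remark}

\begin{lemma}\label{lem:top}
Let $\WW\to\bfA^1$ be projective and trivial over $\Gm$. Then $\WW_0\subseteq\WW$ is a homotopy equivalence. If $\WW$ is a model, then $X=\WW_1\subseteq\WW$ is bijective on $\pi_0$ and surjective on $\pi_1$.
\end{lemma}

\begin{proof}
The sets $\{|t|<\epsilon\}$ form a basis of neighborhoods of $\WW_0$. By the trivialization, their inclusions in $\WW$ are homotopy equivalences. The pair $(\WW,\WW_0)$ can be triangulated, so $\WW_0$ also has a basis of neighborhoods that deformation retract onto it. Interleaving the two bases proves the first claim.

For the second, let $\WW'\to\WW$ be a covering space. It suffices to show that every locally constant function $e\colon\WW'|_X\to\{0,1\}$ extends uniquely to $\WW'$. Each curve $\{p\}\times\Gm$ extends to a map $\bfA^1\to\WW$, so the covering is trivial on it. Hence $\WW'|_{X\times\Gm}$ is pulled back from $X$, and $e$ extends uniquely over the dense open set $t\ne0$. It then extends to the normalization of $\WW'$. The normalization of $\OO_\WW$ modulo $\OO_\WW$ is a coherent sheaf without $t$-torsion. Therefore $e$ is holomorphic on $\WW'$, and so it is locally constant.
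\end{proof}

\begin{prop}\label{prop:pi1}
The inclusion $X\subseteq\XX$ is bijective on $\pi_0$ and $\pi_1$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:top}, only injectivity on $\pi_1$ remains. Treating the components of $\XX$ separately, we may assume that $X$ is connected. Let $G=\pi_1(X)$ and let $\widetilde X$ be the universal cover. By Remark \ref{rem:models}, we may choose a model $\pi\colon\WW\to\XX$ such that $\WW_0$ is reduced and the projection $X\times\Gm\to X$ extends to $q\colon\WW\to X$. Put $\widetilde\WW=q^*\widetilde X$.

For $y\in Y$, let $G_y\subseteq G$ be the image of $\pi_1(E_y)$, defined up to conjugacy. We will show that every $G_y$ is trivial. Since $\pi$ is proper with connected fibers, $\widetilde\WW$ then descends to a covering of $\XX$. That covering restricts to $\widetilde X$ over $X$, which proves injectivity.

Fix $y_0\in Y$ and $m\gg0$. By Lemma \ref{lem:L2}, the module $H=H^0_{(2)}(\widetilde X,\OO_X(m))$ has dimension $P(m)$.

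\emph{Step 1: limits of sections.} The line bundle $\mathscr N=\pi^*\OO(m)$ agrees with $q^*\OO_X(m)$ over $\Gm$. Choose $c\ge0$ with $t^cq^*\OO_X(m)\subseteq\mathscr N\subseteq t^{-c}q^*\OO_X(m)$. Elements of $H[t,t^{-1}]$ are sections of $\mathscr N$ on $\widetilde\WW\setminus\{t=0\}$. Let $M_a$ consist of those that have degree at most $a$ in $t$ and extend holomorphically to $\widetilde\WW$. Then
\begin{equation}\label{eq:sandwich}
\bigoplus_{c\le k\le a}Ht^k\ \subseteq\ M_a\ \subseteq\bigoplus_{-c\le k\le a}Ht^k,
\end{equation}
where the second inclusion follows by restricting to the closures of the curves $\{p\}\times\Gm$.

Fix a hermitian metric on $\mathscr N$ pulled back from $\XX$. For $s\in M_a$ and $\xi\in\WW$, let $\|s\|^2(\xi)$ be the sum of $|s|^2$ over the points above $\xi$. We claim that, on any compact subset of $\WW$, the function $\|s\|$ is bounded by a constant times the norm of $s$ in the right side of \eqref{eq:sandwich}. Away from $t=0$ this follows from the corresponding bound for $H$. Near $t=0$, pass to a resolution of $\WW$ on which $t$ is locally a monomial. Apply the Cauchy inequality on each sheet over a polydisc whose distinguished boundary avoids $t=0$, and sum over the sheets. This proves the claim. Consequently $M_a$ is a closed submodule, and evaluation above $\xi$ is a bounded equivariant map $\mathrm{ev}_\xi\colon M_a\to L^2(G)$.

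\emph{Step 2: sections are locally constant along fibers.} Let $s\in M_a$ and $y\in Y$, and let $E'$ be a resolution of a component of $E_y$. The hermitian bundle $\mathscr N$ is trivial on $E'$. Locally on $E'$, the section $s$ is a bounded family $(s_g)_{g\in G}$ of holomorphic functions, hence a holomorphic map to $L^2(G)$. So $\|s\|^2$ is a smooth plurisubharmonic function on the compact manifold $E'$, and is constant. Applying $\partial\bar\partial$ gives $ds_g=0$ for all $g$.

Thus $s$ is locally constant on the preimage of $E_y$. It follows that, for $\xi\in E_y$, the map $\mathrm{ev}_\xi$ takes values in the $G_y$-invariants of $L^2(G)$. Moreover, if $\mathrm{ev}_\xi(s)=0$, then $s$ vanishes above all of $E_y$.

\emph{Step 3: interpolation.} Let $Z(s)$ be the set of $y\in Y$ such that $s$ vanishes above $E_y$. For a facet $\sigma$, let $Y'_\sigma$ be a resolution of the strict transform of $Y_\sigma$ in $\WW_0$. It is smooth, projective and rational, hence simply connected. On each sheet over $Y'_\sigma$, the section $s$ is the pullback of a form of degree $m$ on $Y_\sigma$. By Step 2, these forms cut out $Z(s)\cap Y_\sigma$.

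Take $T\ni y_0$ as in Lemma \ref{lem:interp}, and choose $\xi_y\in E_y$ for each $y\in T$. If all $\mathrm{ev}_{\xi_y}(s)$ vanish, then $Z(s)=Y$. Since $\WW_0$ is reduced, this means that $s\in tM_{a-1}$. By \eqref{eq:dim},
$$
\dim_GM_a\le\dim_GM_{a-1}+e,\qquad\text{where } e=\sum_{y\in T}\frac1{|G_y|}.
$$
Together with \eqref{eq:sandwich}, this gives $(a-c+1)P(m)\le(a+c+1)e$ for all $a\ge c$. Hence $e\ge P(m)=|T|$, and so $G_{y_0}$ is trivial.
\end{proof}

To reach $\pi_2$ we must also treat coverings that are defined only near a fiber. A gerbe makes these accessible to a global count.

\begin{prop}\label{prop:H1}
Let $\pi\colon\WW\to\XX$ be a projective surjection with connected fibers that is an isomorphism over the generic points of $Y$. Assume that $\WW$ is flat over $\bfA^1$, that $\WW_0$ is reduced, and that $H_1(E_y,\ZZ)=0$ for all $y\notin Y$. Then $H_1(E_y,\ZZ)=0$ for all $y\in Y$. Consequently, pullback $H^2(\Delta,\sA)\to H^2(\WW_0,\sA)$ is injective for every local system $\sA$ of abelian groups on $\Delta$.
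\end{prop}

\begin{proof}
The last assertion follows from the first, by the Leray spectral sequence of $\WW_0\to Y$ and the section of $\nu$. For the first, it suffices to show that the constructible sheaf $R^1\pi_*\mu_\ell$ vanishes for each prime $\ell$. Suppose that its support, which lies in $Y$, has dimension $d\ge0$.

\emph{Step 1: reduction to finite support.} Replace $\XX$, $\WW$, $Y$ and the $Y_\tau$ by the preimages of a general linear subspace of codimension $d$ in $\PP^{n-1}$, and discard the faces for which $Y_\tau$ becomes empty. By Bertini's theorem, $Y$ and $\WW_0$ remain reduced. After shrinking $\bfA^1$ around $0$, both families are flat and the fibers $\XX_t$ are reduced. Each $Y_\tau$ is still a linear space on which $V(x^\tau)$ is reduced. Formula \eqref{eq:chi} still holds, and $\pi$ is still an isomorphism over the generic points of $Y$. By proper base change, $R^1\pi_*\mu_\ell$ now has finite nonempty support. Choose a global section $\eta$ of it and a point $y_0\in Y$ with $\eta_{y_0}\ne0$.

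\emph{Step 2: a twisted bundle.} The $\mu_\ell$-torsors on $\pi^{-1}(U)$ that represent $\eta$, for $U$ \'etale over $\XX$, form a $\mu_\ell$-gerbe on $\XX$. By Gabber's theorem \cite[Theorem 4.2.1]{CTS}, a $\mu_\ell$-gerbe on a quasi-projective scheme carries a twisted vector bundle $\mathscr E$ of positive rank. For $k$ divisible by $\ell$, the bundle $\Sym^k\mathscr E$ is an ordinary bundle on $\XX$. A trivialization of the gerbe over a scheme $Z\to\XX$ turns $\mathscr E|_Z$ into an ordinary bundle $\FF_Z$, and
\begin{equation}\label{eq:sym}
\Sym^k\FF_Z\cong(\Sym^k\mathscr E)|_Z\qquad\text{whenever }\ell\mid k.
\end{equation}

The gerbe has a tautological trivialization over $\WW$, which gives a bundle $\FF$ on $\WW$. On $E_y$ this bundle is a sum of copies of the line bundle associated with a $\mu_\ell$-torsor of class $\pm\eta_y$. The trivialization descends to $\XX\setminus Y$, where $\eta$ vanishes. So for $t\ne0$, the bundle $\FF|_{\WW_t}$ is the pullback of a bundle $\FF_t$ on $\XX_t$.

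For a facet $\sigma$, let $Y'_\sigma$ be a resolution of the strict transform of $Y_\sigma$. The map $Y'_\sigma\to Y_\sigma$ is a birational morphism of smooth projective varieties, so its fibers are simply connected. The trivialization therefore descends along it, and $\FF|_{Y'_\sigma}$ is the pullback of a bundle $\FF_\sigma$ on $Y_\sigma$. For each face $\tau$, fix a facet $\sigma\supseteq\tau$ and put $\FF_\tau=\FF_\sigma|_{Y_\tau}$.

\emph{Step 3: a lower bound.} Consider the equation
$$
\chi\bigl(\XX_t,(\Sym^k\FF_t)(m)\bigr)=\sum_\tau\chi\bigl(Y_\tau,(\Sym^k\FF_\tau)(m-|\tau|)\bigr).
$$
It holds when $\ell\mid k$, by \eqref{eq:sym}, flatness and \eqref{eq:chi}. Both sides are polynomials in $k\ge0$, since they are Euler characteristics of twists of $\OO(k)$ on projective bundles. So the equation holds for $k=1$. For $m\gg0$ and general $t$, semicontinuity and Serre vanishing now give
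\begin{equation}\label{eq:lower}
h^0(\WW_0,\FF(m))\ge h^0(\WW_t,\FF(m))\ge h^0(\XX_t,\FF_t(m))=\sum_\tau h^0(Y_\tau,\FF_\tau(m-|\tau|)).
\end{equation}

\emph{Step 4: an upper bound.} Consider a section of the line bundle of a $\mu_\ell$-torsor on $E_y$. Its $\ell$-th power is a constant, so the section is either zero or nowhere zero. In the second case the torsor is trivial. Hence a section of $\FF(m)$ on $\WW_0$ that vanishes at one point of $E_y$ vanishes on all of $E_y$, and every section vanishes on $E_{y_0}$.

Order the faces by increasing dimension, and filter $H^0(\WW_0,\FF(m))$ by requiring vanishing over more and more of the $Y_\tau$. The filtration ends at zero because $\WW_0$ is reduced. Restricting to $Y'_\sigma$ and descending to $Y_\sigma$ embeds the graded piece for $\tau$ into the space of sections of $\FF_\tau(m)$ that vanish on $V(x^\tau)$. This space is $H^0(Y_\tau,\FF_\tau(m-|\tau|))$. For the face with $y_0\in Y_\tau^\circ$, the image consists of sections vanishing at $y_0$, so it is a proper subspace when $m\gg0$. This contradicts \eqref{eq:lower}.
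\end{proof}

We next construct $\rho$. Let $F_j\subseteq X^\Ber$ be the closed set on which $e^{-\omega_j}|x_j|$ is maximal among the numbers $e^{-\omega_k}|x_k|$. If $\tau\notin\Delta$, there is a homogeneous $f\in I$ with $\mathrm{in}_\omega(f)=x^\tau$. At a point of $\bigcap_{j\in\tau}F_j$, the term $x^\tau$ would have larger absolute value than every other term of $f$. Since $f$ vanishes on $X$, this intersection is empty. By compactness, there are open sets $U_j\supseteq F_j$ whose nerve is still contained in $\Delta$. A partition of unity subordinate to them defines
$$
\rho\colon X^\Ber\longrightarrow|\Delta|.
$$
Its homotopy class does not depend on the $U_j$ or on the partition of unity.

\begin{remark}\label{rem:Cech}
On any space, an open cover whose nerve is contained in $\Delta$ allows one to pull back torsors, local systems and cohomology classes from $\Delta$ by the \v Cech construction. For $\{U_j\}$ this is pullback along $\rho$. For the cover of $Y$ by the sets $\{x_j\ne0\}$, it makes sense in the Zariski topology, and in the Euclidean topology it is pullback along $\nu$. Form $\mathfrak Z$ from $\XX$. Then $r$ maps the preimage of $\{x_j\ne0\}\subseteq Y$ into $F_j$. So the pullbacks from $\Delta$ to $\mathfrak Z$ through $Y$ and through $X^\Ber$ agree.
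\end{remark}

\begin{lemma}\label{lem:dies}
Let $X'\to X$ be the identity or a projective resolution. Suppose that $\alpha\in H^i(\Delta,\sA)$ pulls back to zero on $X'^{\,\Ber}$. After replacing $\omega$ by a multiple, the map $X'\times\Gm\to\XX$ extends to a projective morphism $\WW\to\XX$ such that $\WW|_{\Gm}=X'\times\Gm$, the family $\WW$ is flat over $\bfA^1$, the fiber $\WW_0$ is reduced, and $\alpha$ pulls back to zero on $\WW_0$.
\end{lemma}

\begin{proof}
Form $\mathfrak Z$ from the closure of $X'\times\Gm$ in $X'\times\XX$. As in Remark \ref{rem:Cech}, the class $\alpha$ vanishes on $\mathfrak Z$. By Remark \ref{rem:RZ}, it vanishes on the special fiber of some blow-up in the Zariski topology, and hence also in the Euclidean topology. Now apply the reduced fiber theorem to this blow-up.
\end{proof}

We can now prove the three positive results.

\begin{proof}[Proof of Theorem \ref{thm:pi1}]
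The first assertion follows from Proposition \ref{prop:pi1} and Lemmas \ref{lem:moment} and \ref{lem:top}.

For the second, we adapt the proof of \cite[Proposition 4.2]{Ram}. Extend $\LL$ to $\XX$, put $\mathscr V=\LL\otimes\OO_\XX$, and write $f\colon\XX\to\bfA^1$ for the projection. By Lemma \ref{lem:moment}, the composite
$$
H^i(\Delta,\LL)\longrightarrow H^i(\XX,\mathscr V)\longrightarrow H^i(Y,\mathscr V|_Y)
$$
is bijective for all $i$. By cohomology and base change, the analytic sheaves $R^if_*\mathscr V$ are locally free near $0$ and commute with restriction to fibers. The map $H^i(\Delta,\LL)\otimes\OO\to R^if_*\mathscr V$ is an isomorphism at $0$, and hence at all small $t$. The trivialization over $\Gm$ identifies its fiber at $t\ne0$ with the map in the statement.

Finally, let $X$ be normal and connected. We may choose $\omega$ with distinct entries. Among the variables that do not vanish identically on $X$, let $x_j$ have the smallest weight, and put $U=X\setminus V(x_j)$. The map $U\times\Gm\to\XX$ extends to $U\times\bfA^1$ and sends $U\times\{0\}$ to a point. So $\pi_1(U)\to\pi_1(\XX)=\pi_1(X)$ is trivial. It is also surjective, because $X$ is normal.
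\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weight}]
Fix a discrete group, and write $\mathrm{Tors}$ for the category of torsors under it. By Remarks \ref{rem:RZ} and \ref{rem:models}, we have functors
$$
\mathrm{Tors}(\Delta)\xrightarrow{\rho^*}\mathrm{Tors}(X^\Ber)\xrightarrow{r^*}\varinjlim_{\WW}\mathrm{Tors}(\WW_{0,\mathrm{Zar}})\longrightarrow\mathrm{Tors}(X),
$$
where $\WW$ runs over models. The last functor passes to the Euclidean topology, extends from $\WW_0$ to $\WW$, and restricts to $X$. It is fully faithful by Lemma \ref{lem:top}, since a scheme has the same connected components in the two topologies. The functor $r^*$ is fully faithful as well. By Remark \ref{rem:Cech} the composite is $\mathrm{sp}^*$, which is an equivalence by Theorem \ref{thm:pi1}. Hence $\rho^*$ is an equivalence, and $\rho$ is bijective on $\pi_0$ and $\pi_1$.

By Lemma \ref{lem:dies} and Proposition \ref{prop:H1}, the map $\rho^*$ is injective on $H^2(-,\sA)$ for every local system $\sA$. On a connected component, take $\sA=\mathrm{Hom}(\ZZ[\pi_1],\QQ/\ZZ)$. Then $H^2(-,\sA)=\mathrm{Hom}(\pi_2(-),\QQ/\ZZ)$ for both spaces, so $\rho$ is surjective on $\pi_2$.

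Suppose that $\alpha\in H^i(\Delta,\QQ)$ satisfies $\rho^*\alpha=0$. By Lemmas \ref{lem:dies} and \ref{lem:top}, it vanishes on some model, and hence on $X$. Theorem \ref{thm:pi1} with $\LL=\CC$ gives $\alpha=0$. So $\rho^*$ is injective on rational cohomology, and it is bijective by Theorems \ref{thm:Ram} and \ref{thm:Ber}.

It follows that the reduced homology groups of the mapping cone of $\rho$ are finite and vanish in degrees at most two. Its reduced integral cohomology therefore vanishes in degrees at most three. This is the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:klt}]
Since $X$ is normal, $\Delta$ is simply connected by Theorem \ref{thm:pi1}. Let $X'\to X$ be a projective resolution and let $\alpha\in H^2(\Delta,\QQ/\ZZ)$. The space $X'^{\,\Ber}$ is contractible, so Lemma \ref{lem:dies} gives $\pi\colon\WW\to\XX$ with $\alpha=0$ on $\WW_0$.

The total space $\XX$ is normal by Remark \ref{rem:models}. So the birational morphism $\pi$ has connected fibers and is an isomorphism over the generic points of $Y$. Its fibers outside $Y$ are those of $X'\to X$. By Takayama's theorem \cite{Tak}, the fibers of a resolution of a klt variety are simply connected. Proposition \ref{prop:H1} now gives $\alpha=0$, and thus $\pi_2(\Delta)=H_2(\Delta,\ZZ)=0$.

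Since klt singularities are rational, the reduced homology groups of $\Delta$ are finite by Theorem \ref{thm:Ram}. By Serre's theorem, so are its homotopy groups. If $\dim\Delta=\dim X\le3$, then $H_3(\Delta,\ZZ)$ is also free, hence zero. In that case $\Delta$ is simply connected and acyclic, so it is contractible.
\end{proof}

\section{Examples}

The examples in Theorem \ref{thm:sharp} come from a single construction. It uses a cover with Klein four group whose branch polynomials have two different possible leading terms.

\begin{notation}
Let $B=\CC[w,x_1,x_2,x_3,u_1,\dots,u_c]$, where $c\ge0$, the variables $w$ and $x_i$ have degree one, and the variables $u$ have positive degree. Fix homogeneous $f_1,f_2,f_3\in B$ of degree three with
$$
f_i\equiv wx_i^2+x_1x_2x_3\pmod{(u_1,\dots,u_c)}.
$$
Let $R$ be the subring of $B[z_1,z_2,z_3]/(z_i^2-f_i)$ fixed by $z\mapsto-z$. Throughout, $\{i,j,k\}=\{1,2,3\}$. The ring $R$ is a free $B$-module with basis $1,y_1,y_2,y_3$, where $y_i=z_jz_k$ has degree three. Let $\Gamma=\{1,g_1,g_2,g_3\}$ be the Klein four group, and let $\chi_i$ be its character with kernel $\{1,g_i\}$.

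We identify a monomial $p\in B$ with its exponent vector $(p_w,p_1,p_2,p_3,\dots)$. Write $a(p)=p_1+p_2+p_3$, and let $b(p)$ be the sum of the exponents of $u_1,\dots,u_c$. Let $Q$ be the simplex of nonnegative real vectors of degree one.
\end{notation}

\begin{definition}
Let $h$ be a linear form on exponent vectors that is integral on monomials of even degree and satisfies $h(x_i)=h(w)+1$ for all $i$. We call $\chi_i$ \textbf{admissible} at a nonnegative vector $p$ if
$$
h(p)<0\ \text{ and }\ p_wp_jp_k\ne0,\qquad\text{or}\qquad h(p)>0\ \text{ and }\ p_1p_2p_3\ne0.
$$
The trivial character is always admissible. The admissible characters at $p$ form a group, and we let $\Gamma_p\subseteq\Gamma$ be their common kernel. Let $D_h$ be the quotient of $Q\times\Gamma$ in which $(p,g)$ and $(p,g')$ are identified whenever $g\Gamma_p=g'\Gamma_p$.
\end{definition}

\begin{prop}\label{prop:construction}
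The scheme $\Proj R$ has an initial complex homeomorphic to $D_h$.
\end{prop}

\begin{proof}
\emph{Step 1: the complex.} Let $\mathcal C$ be the subdivision of $Q$ by the hyperplane $h=0$. The group $\Gamma_p$ is constant on each open cell of $\mathcal C$ and can only grow on its boundary. By \cite[Chapter III, Theorem 4.1]{KKMS}, every lattice polyhedral complex has a dilate with a projective unimodular triangulation. We apply this to the barycentric subdivision of $\mathcal C$. We obtain an even integer $N$, a unimodular triangulation $\mathcal T$ of $NQ$ refining that subdivision, and a rational piecewise linear function $\psi_1$ that is strictly convex with respect to $\mathcal T$ on each cell of $\mathcal C$. By unimodularity, a monomial of degree divisible by $N$ in the cone over a simplex is uniquely a product of vertices of that simplex.

Since $\mathcal T$ refines the barycentric subdivision, each $\tau\in\mathcal T$ has a vertex in the same open cell of $\mathcal C$ as the interior of $\tau$. Hence
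\begin{equation}\label{eq:stab}
\Gamma_p=\bigcap_{v\text{ vertex of }\tau}\Gamma_v\qquad\text{for $p$ in the interior of }\tau.
\end{equation}
Let $\Delta$ be the simplicial complex with faces $\{(v,g\Gamma_v):v\text{ vertex of }\tau\}$, for $\tau\in\mathcal T$ and $g\in\Gamma$. By \eqref{eq:stab}, it triangulates $D_h$.

\emph{Step 2: a filtration.} For integers $\lambda'\gg\lambda\gg0$, put $\psi=\lambda|h|+\psi_1-\lambda'b$, extended homogeneously to the nonnegative orthant. This function is convex, and its domains of linearity are the cones over the maximal simplices $\sigma\in\mathcal T$. Let $\psi_\sigma$ be the linear form that agrees with $\psi$ on $\sigma$. Then $\psi_\sigma\le\psi$, with equality exactly on the cone over $\sigma$.

Call $\sigma$ negative or positive according to the sign of $h$ on its interior. The difference $\psi_\sigma(x_i)-\psi_\sigma(w)$ has the sign of $\sigma$. The unique term of $f_i$ of largest $\psi_\sigma$-weight is $wx_i^2$ if $\sigma$ is negative, and $x_1x_2x_3$ if $\sigma$ is positive. Write $f_i$ as this term times $1+\epsilon_i$.

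Let $\widehat B_\sigma$ be the ring of series in Laurent monomials that have finitely many terms above any given $\psi_\sigma$-weight. For $g\in\Gamma$, define a $B$-algebra map $\iota_{\sigma,g}\colon R\to\widehat B_\sigma$ by
$$
y_i\longmapsto\chi_i(g)\sqrt{1+\epsilon_j}\sqrt{1+\epsilon_k}\cdot
\begin{cases}wx_jx_k&\text{if $\sigma$ is negative,}\\ x_1x_2x_3&\text{if $\sigma$ is positive.}\end{cases}
$$
This respects the relations $y_i^2=f_jf_k$ and $y_jy_k=f_iy_i$. Define the weight of $s\in R$ to be the largest $\psi_\sigma$-weight of a term of $\iota_{\sigma,g}(s)$, taken over all $(\sigma,g)$. Its leading form is the tuple, indexed by $(\sigma,g)$, of the parts of that weight. Weights define a multiplicative filtration on the Veronese ring $R^{(N)}$. Leading forms embed $\operatorname{gr}R^{(N)}$ in a product of Laurent polynomial rings.

\emph{Step 3: leading forms.} For a monomial $p$ and a function $\phi\colon\Gamma\to\CC$, let $[p,\phi]$ be the tuple whose entry at $(\sigma,g)$ is $\phi(g)p$ if $p$ lies in the cone over $\sigma$, and zero otherwise. The ring $R^{(N)}$ has a basis consisting of the elements $q$ and $qy_i$ of degree divisible by $N$, with $q$ a monomial. The leading form of $q$ is $[q,1]$.

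For $qy_i$, put $q^-=qwx_jx_k$ and $q^+=qx_1x_2x_3$. Then $q^+=q^-x_i/w$, and $h(q^-)$ and $h(q^+)$ are consecutive integers. Suppose that $h(q^-)<0$. Then $h(q^+)\le0$, so $q^+$ lies in the cone over a negative simplex $\sigma$, and
$$
\psi(q^+)=\psi_\sigma(q^+)<\psi_\sigma(q^-)\le\psi(q^-).
$$
So the leading form of $qy_i$ is $[q^-,\chi_i]$. Otherwise $h(q^+)>0$ and $h(q^-)\ge0$, and the symmetric argument gives $[q^+,\chi_i]$.

The leading forms of our basis are therefore the tuples $[p,\chi]$, where $p$ has degree divisible by $N$ and $\chi$ is admissible at $p$, and each occurs once. They are linearly independent, so they form a basis of $\operatorname{gr}R^{(N)}$.

\emph{Step 4: the initial ideal.} The admissible characters at $p$ span the functions on $\Gamma/\Gamma_p$. So another basis consists of the tuples $[p,\mathbf 1_C]$, where $C$ is a coset of $\Gamma_p$. The product $[p,\mathbf 1_C][p',\mathbf 1_{C'}]$ equals $[pp',\mathbf 1_{C\cap C'}]$ if $p$ and $p'$ lie in a common cone, and is zero otherwise. By \eqref{eq:stab} and unimodularity, $\operatorname{gr}R^{(N)}$ is the Stanley--Reisner ring of $\Delta$.

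Lift its generators $[v,\mathbf 1_C]$ to $R_N$. The lifts generate $R^{(N)}$, and their ideal of relations has initial ideal $I_\Delta$ for the weights $\psi(v)$. Any term order refining these weights gives the same initial ideal.
\end{proof}

In the examples below, $K$ is the triangle with homogeneous coordinates $[p_1:p_2:p_3]$. Glue four copies of $K$, indexed by $\Gamma$, by identifying the copies $g$ and $gg_i$ along the side $p_i=0$. The result is $\RP$, divided into four triangles by the coordinate lines. Let $M$ be the mapping cone of the projection $\RP\to K$. Since $K$ is contractible, $M\simeq\Sigma\RP$.

\begin{example}\label{ex:three}
Let $c=0$, so that $f_i=x_i(wx_i+x_jx_k)$. The product $f_1f_2f_3$ is square-free, so $V=\Proj R$ is a normal threefold.

First take $h=p_w+2a$, which is positive on $Q$. Then $D_h$ consists of four tetrahedra glued along the three facets through the vertex $w$. It is a cone, hence contractible.

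Next take $h=(a-p_w)/2$. The slice $h=0$ of $D_h$ is a single copy of $K$. The part $h\ge0$ is a mapping cylinder and deformation retracts onto this slice. In the part $h\le0$, the slices with $0<a<1/2$ are copies of $\RP$ and the slice $a=0$ is a point. So this part is $M$, and $D_h\simeq\Sigma\RP$.
\end{example}

\begin{example}\label{ex:wps}
Let $c\ge1$ and $h=a-b$. Since $h(w)=0$, the part $h\ge0$ of $D_h$ is a cone with apex $w$, and the part $h=0$ is a convex polytope. Both are contractible, so $D_h$ is homotopy equivalent to its part $h\le0$. We slice this part by the value of $p_w$. The slice $p_w=1$ is a point, and the slice $p_w=0$ is a convex polytope. Each intermediate slice is the product of $M$, with cone parameter $a/b\in[0,1]$, and the simplex spanned by $u_1,\dots,u_c$. Hence
$$
D_h\simeq\Sigma M\simeq\Sigma^2\RP.
$$
In particular, take $c=3$, $\deg u_i=3$ and $f_i=wx_i^2+x_1x_2x_3+u_i$. Then $B[z]/(z_i^2-f_i)$ is the polynomial ring in the variables $w,x_i,z_i$, and $\Proj R=\PP(2,2,2,2,3,3,3)$.
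\end{example}

\begin{example}\label{ex:four}
Take one variable $u$ of degree one. Put $\bar f_i=x_i(wx_i+x_jx_k)$ and $f_i=\bar f_i+uq_i$, where the $q_i$ are general quadrics. Then $X=\Proj R$ is a normal finite cover of $\PP^4$, with ramification index two along each cubic $C_i=V(f_i)$. So $K_X$ is the pullback of $K_{\PP^4}+\frac12\sum C_i$. This divisor has degree $-\frac12$, and hence $-K_X$ is ample.

To see that $X$ is klt, it suffices to show that $(\PP^4,\frac12\sum C_i)$ is klt \cite[Proposition 5.20]{KM}. The cubic $C_i$ is a general member of a linear system with base ideal $(u,\bar f_i)$. By Bertini's theorem on a log resolution of these ideals, it is enough to check that
$$
A(v)>\tfrac12\sum_i\min\{v(u),v(\bar f_i)\}
$$
for every divisorial valuation $v$, where $A$ is the log discrepancy on $\PP^4$. The right side is zero unless $v$ is exceptional with center in $V(u)$, and it is always at most $v(u)+\frac12v(\bar f_1)$. On $V(u)=\PP^3$, the divisor $V(\bar f_1)$ is the sum of two distinct smooth surfaces, so $(\PP^3,\frac12V(\bar f_1))$ is klt. By inversion of adjunction \cite[Theorem 5.50]{KM}, the pair $(\PP^4,V(u)+\frac12V(\bar f_1))$ is plt near $V(u)$. This gives the required inequality.
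\end{example}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The initial complexes exist by Proposition \ref{prop:construction} and Examples \ref{ex:three}--\ref{ex:four}. It remains to check the statements about $\rho$.

Apply Theorem \ref{thm:weight} to the second initial complex of $V$. It shows that $\pi_2(V^\Ber)$ surjects onto $\pi_2(\Sigma\RP)=\ZZ/2$, and that $H^3(V^\Ber,\ZZ)$ contains $H^3(\Sigma\RP,\ZZ)=\ZZ/2$. Since the first initial complex is contractible, this proves (i). The Berkovich space of a weighted projective space is contractible by Theorem \ref{thm:Ber}, whereas $\pi_3(\Sigma^2\RP)\cong H^4(\Sigma^2\RP,\ZZ)\cong\ZZ/2$. This proves (ii).
\end{proof}

\end{document}
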